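\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}
\def\cC{\mathcal C}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cM{\mathcal M}
\def\vt{\vartheta}
\def\la{\lessapprox}

\begin{document}

\title{Three-point configurations in high dimensions at the Falconer exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in high dimensions the exponent $\frac d2$ governs triangles as well as distances. If $d>800$ and a compact set $E\subset\R^d$ has Hausdorff dimension greater than $\frac d2$, then the set of congruence classes of triangles with vertices in $E$ has lower Minkowski dimension three. If $d>400$, this set has positive measure provided $E$ carries a Frostman measure of exponent greater than $\frac d2$ which decays near hyperplanes and branches in the same way at a positive proportion of its points. The branching itself is arbitrary. The exponent is sharp in both statements. The proof rests on a localized $L^2$ estimate for the operator which matches pairs of equal distances.
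\end{abstract}

\maketitle

\section{Introduction}

Falconer \cite{F} asked how large a compact set $E\subset\R^d$ must be in order to determine a set of distances of positive length. After forty years of partial results, OpenAI \cite{OAI} showed that $\dim_{\mathcal H}(E)>\frac d2$ suffices; a simplified proof is in \cite{ILLLR}. A distance is a congruence class of pairs, and the next case concerns
$$T_2(E)=\{(|x-y|,|x-z|,|y-z|):x,y,z\in E\}\subset\R^3 .$$

\centerline{{\bf Q:} \it Does $\dim_{\mathcal H}(E)>\frac d2$ force $T_2(E)$ to be three-dimensional?}
\medskip

In the plane, Greenleaf and Iosevich \cite{GI} gave the sufficient condition $\dim_{\mathcal H}(E)>\frac74$ for $\mathcal L^3(T_2(E))>0$. This was lowered to $\frac85$ in \cite{GILP}, which also records an example of Erdo\u gan and Iosevich showing that $\frac32$ is necessary. So the answer to {\bf Q} is negative for $d=2$. In $\R^d$, positive measure is known above $\frac{d+3}2$ \cite{EHI}, above $\frac{2d+1}3$ \cite{GILP} and above $\frac{d+2}2$ \cite{IPPS}. Falconer's lattice example shows that one cannot go below $\frac d2$. We reach this exponent when $d$ is large.

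\begin{theorem}\label{main}
Let $E\subset\R^d$ be compact, and let $\mu$ be a probability measure on $E$ with
\begin{equation}\label{frost}
\mu(B(x,r))\lesssim r^s\quad\text{for some }s>\tfrac d2 .
\end{equation}

(i) If $d>800$, then $T_2(E)$ has lower Minkowski dimension $3$.

(ii) Let $d>400$. Suppose that for some $\kappa>0$, uniformly over hyperplanes $H$,
\begin{equation}\label{decay}
\mu\{x:\operatorname{dist}(x,H)\le r\}\lesssim r^\kappa ,
\end{equation}
and that for some function $g$ and all $x$ in a set of positive $\mu$-measure,
\begin{equation}\label{homog}
\mu(B(x,r))=g(r)\,r^{o(1)}\quad\text{as }r\to0 .
\end{equation}
Then $\mathcal L^3(T_2(E))>0$.
\end{theorem}

By Frostman's lemma, part (i) applies to every compact set with $\dim_{\mathcal H}(E)>\frac d2$. In part (ii) the function $g$ need not be a power, so there is no restriction on the packing dimension. Both parts fail below $\frac d2$; see Sec.~\ref{sharp}, which also contains a consequence for finite sets. We have not been able to remove \eqref{decay} and \eqref{homog} from part (ii), or to treat small $d$. The numbers $400$ and $800$ are not optimized.

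The proof counts pairs of congruent triangles. Once the two apexes are fixed, congruence of the bases becomes a null relation for a quadratic form of signature $(d-1,d-1)$. In Sec.~\ref{reduction} we reduce the theorem to a count of triangles with a short base. In Sec.~\ref{tooperator} this count is reduced to an operator estimate, which is proved in Sec.~\ref{operator}. Sections \ref{fourier} and \ref{typical} supply the Fourier analysis and the projection estimates.

Several ideas are borrowed. Doubling the variables is the group-action form of Mattila's integral \cite{M,GILP}. We discard bad directions as in \cite{GIOW}, use branching profiles and linearization as in \cite{KS}, and separate high from low frequencies as in \cite{GSW}. Shortening a range of scales from both ends, at minima of the profile, is the main idea of \cite{OAI} as explained in \cite{ILLLR}; Step 3 of Sec.~\ref{operator} is a localized operator version of it. Lemma \ref{thin} obtains thin planes by iterated radial projection, in the spirit of \cite{BOZ}. The one substantial result that we quote without proof is Ren's radial projection theorem \cite{Ren}.

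\subsection{Notation}
Put $\sigma=\frac1{100}$ and $\epsilon=s-\frac d2$. Let $1/\zeta$ be a large multiple of $10$, let $\eta=\zeta^5$, and let $R\to\infty$ through powers of $2^{1/\eta}$. A \emph{scale} is an element of $\eta\mathbb Z\cap[0,1]$. The letters $a,h,i,l,p,q,u,v$ denote scales. A point is \emph{$v$-near} a set if it lies within $R^{-v+100\eta}$ of it.

Constants in $\lesssim$ are independent of $R$, and those in $O(\cdot)$ are also independent of $\zeta$. We write $X\la Y$ for $X\le R^{o(1)}Y$. Some definitions contain a tolerance $\la$. Estimates for such quantities are asserted for every tolerance $R^{o(1)}$, and the right side may use a larger tolerance than the left. This is harmless, since the number of steps is always bounded in terms of $\eta$. Errors which are $O(R^{-M})$ for every $M$ are omitted.

\section{Reduction of the proof to a count of congruent triangles}\label{reduction}

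\subsection{Profiles}
Assume $E\subset[0,1)^d$ and $d>400$. Take three balls of radius $\gtrsim1$ which are small compared with the altitudes of the triangle formed by their centres. Let $P_1,P_2,P_3$ be subsets of them, with $\mu(P_j)\gtrsim1$, that have a common \emph{profile} $f$. This means that every dyadic cube of side $R^{-u}$ meeting some $P_j$ has measure between $R^{-f(u)-\eta}$ and $R^{-f(u)}$.

A \emph{$u$-cube} is a nonempty intersection of such a cube with some $P_j$, and $Q_u(x)$ is the one containing $x$. Choose a point in each $u$-cube, called its centre, and let $\mu_u$ give mass $R^{-f(u)}$ to each centre. A $u$-cube contains at most $R^{f(v)-f(u)+\eta}$ $v$-cubes. Set
$$F(u)=f(u)-\tfrac d2u,\qquad F_*(u,v)=\min_{[u,v]}F,\qquad \Delta(u,v)=F(u)-F_*(u,v).$$
By \eqref{frost} and by counting cubes,
\begin{equation}\label{lip}
F(0)\le0,\qquad F(u)\ge\epsilon u-2\eta,\qquad |F(u)-F(v)|\le d|u-v|+O(\eta).
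\end{equation}

A tuple $(y_0,\dots,y_{200})$ is \emph{thin} if its simplex has volume at least $R^{-\eta}$ and, for $t\ge R^{-1}$, the $t$-neighbourhood of its affine span has measure at most $R^\eta t^{d/2}$. Subtuples of thin tuples, and their spans, are also called thin. Let $\rho$ be the $\mu^{201}$-measure of the tuples that are not thin.

\begin{lemma}\label{thin}
If $\mu$ gives no mass to hyperplanes, then $\rho\to0$. If \eqref{decay} holds, then $\rho\lesssim R^{-c}$ for some $c=c(\eta)>0$.
\end{lemma}

\subsection{Good pairs and good planes}
For a $u$-cube $Q$ and a unit vector $\omega$, let
$$e(Q,\omega,v)=R^{2f(u)+v-u}\,\mu_v^2\{(x,x_1)\in Q^2:|\omega\cdot(x-x_1)|\le R^{-v}\}.$$
Let $x,z$ lie in different sets $P_j$, and let $\omega$ be the direction of $x-z$. The pair is \emph{good} if the following hold for all $u\le v$, and also with $x,z$ interchanged.
\begin{itemize}
\item[(L1)] At most $R^{F(v)-F_*(u,v)+O(\eta)}$ $v$-cubes are $u$-near $x$ and $v$-near the line $xz$.
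\item[(L2)] If $l=2v-u\le1$, each of these cubes $Q$ has $e(Q,\omega,l)\le R^{F(v)-F_*(u,v)+\Delta(v,l)+O(\eta)}$.
\item[(L3)] If $v\le2u+100\eta$, the part of $Q_u(x)$ that is $v$-near $x+\omega^\perp$ has $\mu_v$-measure at most $R^{-f(u)-(v-u)+\sigma\Delta(u,v)+O(\eta)}$.
\end{itemize}
A pair $(x,z)$ is \emph{$l$-good} if $Q_l(x)\times Q_l(z)$ contains a good pair.

Let $Q,S$ be $p$-cubes. Restrict $\mu_l^3$ to the triples $(x,x_1,z)\in Q\times Q\times S$ for which $(x,z)$ and $(x_1,z)$ are $l$-good, and push it forward by $(|x-z|,|x_1-z|,\omega\cdot(x-x_1))$. Call the result $\nu$, and define the \emph{hinge energy}
$$H(Q,S,\omega;l',l)=R^{6f(p)+2l+l'-3p}\,\nu^2\{|t_1-t_1'|,|t_2-t_2'|\le R^{-l},\ |t_3-t_3'|\le R^{-l'}\}.$$
Let $z\in P_3$, and let $\Pi$ be a $2$-plane through $z$ meeting $P_1$ and $P_2$. We call $\Pi$ a \emph{good plane with apex $z$} if the following hold at all scales.
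\begin{itemize}
\item[(P1)] At most $R^{\sigma F(v)+O(\eta)}$ $v$-cubes are $v$-near $\Pi$.
\item[(P2)] Suppose $(1+\sigma)F(h+i)+C\eta<(1-\sigma)(F(h)+F(i))$, where $C=C(d)$ is large. Then no two points of $P_1$, or of $P_2$, that are $(h+i)$-near $\Pi$ subtend at $z$ an angle in $[R^{-h-2\eta},R^{-h+\eta}]$.
\item[(P3)] Let $p\le l'\le\min(l,2p+100\eta)$, and let $Q\subset P_1\cup P_2$ be a $p$-cube that is $p$-near $\Pi$. If $\omega$ is the direction in $\Pi$ perpendicular to the line from $z$ to the centre of $Q$, then
$$H(Q,Q_p(z),\omega;l',l)\le K(p,l):=R^{\sigma F(p)+(1+\sigma)\Delta(p,l)+O(\zeta)} .$$
\end{itemize}

\begin{proposition}\label{good}
Outside a subset of $P_1\times P_2\times P_3$ of $\mu^3$-measure $\lesssim R^{-\eta}+\rho^{\sigma}$, the pairs $(x,z)$ and $(y,z)$ are good and the plane $xyz$ is good with apex $z$.
\end{proposition}

Lemma \ref{thin} and Proposition \ref{good} are proved in Sec.~\ref{typical}.

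A triple $(x,y,z)\in P_1\times P_2\times P_3$ is \emph{$l$-good} if $(x,z)$ and $(y,z)$ are $l$-good, and $x,y$ lie within $\la R^{-l}$ of a good plane with apex in $Q_l(z)$. The quantity to be estimated is
$$\cT(l)=R^{3l}\mu_l^6\{\text{pairs of $l$-good triples whose side lengths differ by }\la R^{-l}\}.$$
Put $\cT^*(l)=\max_{i\le l}\cT(i)$, and note that $\cT(0)\la1$.

\subsection{Null pairs}
Give $\R^n\times\R^n$ the form $\langle(x,x'),(y,y')\rangle=x\cdot y-x'\cdot y'$. The letter $\vt$ denotes a null unit vector. A \emph{marking} specifies, for all $i,l$, a set of pairs $(X,\vt)$ called \emph{$(i,l)$-marked}. We require that marks persist when $l$ is decreased. For $i\le\frac l2-2\eta$ we also require that they persist, with a larger tolerance, under the following moves:
\begin{equation}\label{moves}
\begin{gathered}
\text{changing the sign of $\vt$, or moving it by }\la R^{-i};\\
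\text{moving $X$ by }\la R^{2i-l+3\eta}\text{ along $\vt$, or by }\la R^{i-l+3\eta}\text{ in any direction.}
\end{gathered}
\end{equation}
Let $I(h,l)$ be the largest scale not exceeding $\max(0,\frac{l-h}2-2\eta)$. Let $\lambda_1,\lambda_2$ be measures of mass $R^{O(1)}$ on a bounded set, each with a marking. Define $\cC(h,l)[\lambda_1,\lambda_2]$ as $R^{l+(n-1)h}$ times the measure of the pairs $(X,Y)$ such that
$$R^{-h-\eta}\la|X-Y|\la R^{-h},\qquad|\langle X-Y,X-Y\rangle|\la R^{-h-l},$$
and such that, for each $i\le I(h,l)$, both $(X,\vt)$ and $(Y,\vt)$ are $(i,l)$-marked for some $\vt$ within $\la R^{-i}$ of the direction of $X-Y$. We abbreviate $[\lambda,\lambda]$ to $[\lambda]$.

For $i\le q\le l\le q+i+10\eta$, define the \emph{plank count}
$$\cP(q,i,l)[\lambda]=R^{l+(n-1)(q-i)}\sum_\vt\lambda^2(A_\vt).$$
Here $\vt$ runs over an $R^{-i}$-net, and $A_\vt$ consists of the pairs for which $(X,\vt),(Y,\vt)$ are $(i,q+i)$-marked and
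$$|X-Y|\le R^{i-q+30\eta},\quad\operatorname{dist}(X-Y,\R\vt)\le R^{-q+30\eta},\quad|\langle X-Y,\vt\rangle|\le R^{-l+30\eta}.$$
Expanding the form about $\R\vt$ gives
\begin{equation}\label{short}
\cC(h,l)\la\cP(h+i,i,l)\qquad\text{if }i\le I(h,l)\text{ and }l\le h+2i+10\eta .
\end{equation}

An \emph{$i$-cutoff} is a function $\chi_i(X,D)$ of size $\la1$ with two properties. It vanishes unless the direction of $D$ is within $\la R^{-i}$ of some $\vt$ with $(X,\vt)$ $(i,l)$-marked. It is smooth on the scale $1$ in $\log|D|$, and on the scales \eqref{moves} in $X$ and in the direction of $D$. Summing over caps of directions, one constructs a nonnegative $i$-cutoff equal to $1$ on the marked set.

\begin{lemma}\label{highlow}
Let $l-h\ge10\eta$ and $i_1\le i_0=I(h,l)$. Write $\lambda_j=\sum_k\lambda_{j,k}$. Suppose that for every $(i_0,l)$-marked $(X,\vt)$, the tube about $X$ described in \eqref{moves} meets at most $T_j$ of these pieces. Put
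$$\cM_j=T_j\sum_k\Big(\cP(l-i_1,i_1,l)[\lambda_{j,k}]+\sum_{h<h'\le l-2i_1}\cC(h',l-6\eta)[\lambda_{j,k}]\Big),$$
where only $h'\le l-10\eta$ occur.

(a) We have $\cC(h,l)[\lambda_1,\lambda_2]\la\cC(h,l-\eta)[\lambda_1,\lambda_2]+R^{O(\eta)}(\cM_1\cM_2)^{1/2}$.

(b) Let $\widehat\psi$ be supported in $R^{-\eta}\la|\tau|\la1$, with $|(\tau\partial_\tau)^M\widehat\psi|\la1$ for all $M$. Let $\chi$ be a smooth cutoff to $R^{-h-\eta}\la|D|\la R^{-h}$, and let $\chi_i,\chi_i'$ be $i$-cutoffs. With $D=X-Y$, the integral of
$$R^{l+(n-1)h}\chi(D)\,\psi\big(R^{h+l}\langle D,D\rangle\big)\prod_{i\le i_0}\chi_i(X,D)\chi_i'(Y,D)$$
against complex measures dominated by $\lambda_1$ and $\lambda_2$ has modulus $\lesssim R^{O(\eta)}(\cM_1\cM_2)^{1/2}$.
\end{lemma}

This is proved in Sec.~\ref{fourier}.

\subsection{Fixing the apexes}
Fix $Z=(z,z')\in P_3^2$. For $x,x'\in P_1\cup P_2$, let $\theta_x,\theta_x'$ be the directions of $x-z$ and $x'-z'$. Choose coordinates in which all these directions have last coordinate $\gtrsim1$. Let $w_X$ be the sum of the two last coordinates, and put $\tilde X=(\theta_x,\theta_x')/w_X$. Deleting these two coordinates from $\tilde X$ gives a point $X\in\R^n\times\R^n$, where $n=d-1$. The deleted coordinates have sum $1$ and difference $-\langle X,X\rangle$. Hence the map $(\theta_x,\theta'_x)\mapsto X$ is bi-Lipschitz, and
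\begin{equation}\label{chart}
w_Xw_Y\langle X-Y,X-Y\rangle=|\theta_x-\theta_y|^2-|\theta_x'-\theta_y'|^2 .
\end{equation}
As $X$ moves along a null line with velocity $\vt$, the lift $\tilde X$ moves with a constant velocity $\tilde\vt$.

For $j=1,2$, let $\lambda_{Z,j}$ be the image under $(x,x')\mapsto X$ of $R^l\mu_l^2$, restricted to those $(x,x')\in P_j^2$ for which
\begin{equation}\label{adj}
(x,z)\text{ and }(x',z')\text{ are $l$-good},\qquad\big||x-z|-|x'-z'|\big|\la R^{-l}.
\end{equation}
For $l'\le l$, declare $(X,\vt)$ to be $(i,l')$-marked if the following hold.
\begin{itemize}
\item[(M1)] There are good planes with apexes in $Q_l(z)$ and $Q_l(z')$, parallel to subspaces $V$ and $V'$, such that $\tilde X$ is within $\la R^{i-l'+3\eta}$, and $\tilde\vt$ within $\la R^{-i}$, of $V\times V'$.
\item[(M2)] Some pair of triples counted by $\cT(i)$ has apexes in $Q_i(z)$ and $Q_i(z')$, and the line through its two points in $\R^{2n}$ is within $\la R^{-i}$ of $(X,\vt)$ in position and direction.
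\end{itemize}
Both conditions are stable under \eqref{moves}. Write $dZ=d\mu_l(z)\,d\mu_l(z')$ and, for either $j$,
$$\cC(h,l',l)=\int\cC(h,l')[\lambda_{Z,j}]\,dZ,\qquad\cP(q,i,l',l)=\int\cP(q,i,l')[\lambda_{Z,j}]\,dZ .$$
When Lemma \ref{highlow} is applied to $\lambda_{Z,j}$ at scales $(h,l')$, the pieces will come from products of $p$-cubes with $p\le\frac{h+l'}2$. By (M1) and (P1), we may then take
\begin{equation}\label{T}
T_j=R^{2\sigma F(p)+O(\eta)} .
\end{equation}

\begin{proposition}\label{local}
We have $\int\|\lambda_{Z,j}\|^2dZ\lesssim R^{O(\zeta)}$, where $\|\cdot\|$ is total mass. Let $b_0>0$, and let $\zeta$ be small in terms of $b_0$. If $h\le l'\le l$ and $F\ge b\ge b_0$ on $[h,l]$, then
$$\cC(h,l',l)+\cP(l',0,l',l)\lesssim R^{-1.4b+O_{b_0}(\zeta)}\,\cT^*(l/2).$$
\end{proposition}

\subsection{Proof of Theorem \ref{main}}
Let $\gamma$ be the reciprocal of a large integer. Take $\zeta$ small in terms of $\epsilon\gamma$, and such that $\gamma$ is a scale. Let $\gamma\le l'\le l$, put $b=\epsilon l'/4$, and let $p$ be the largest scale with $F(p)\le b$. By \eqref{lip}, $p\le l'/3$ and $F\ge b-O(\eta)$ on $[p-\eta,1]$.

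Apply Lemma \ref{highlow} to $\lambda_{Z,1},\lambda_{Z,2}$ at scales $(0,l')$, with $i_1=0$ and pieces given by $p$-cubes. A piece has diameter $\lesssim R^{-p}$, so only $h'\ge p-\eta$ contribute. By \eqref{T} and Proposition \ref{local},
\begin{equation}\label{gain}
R^{O(\eta)}\int(\cM_1\cM_2)^{1/2}dZ\lesssim R^{-\epsilon l'/4}\,\cT^*(l/2).
\end{equation}
By \eqref{chart}, $\cT(l)\la\int\cC(0,l)[\lambda_{Z,1},\lambda_{Z,2}]\,dZ$, since a configuration counted by $\cT(l)$ supplies its own marks. Use Lemma \ref{highlow}(a) to lower the second scale to $\gamma$, and then bound the count by the total masses. This gives
$$\cT(l)\la R^{\gamma+O(\zeta)}+R^{-\epsilon\gamma/4}\cT^*(l/2).$$
By induction on $l$,
\begin{equation}\label{energy}
\cT(l)\lesssim R^{2\gamma}\qquad(0\le l\le1).
\end{equation}

\emph{Part (i).} Restrict $\mu$ to an affine subspace of least dimension that has positive measure. Its dimension is at least $s>400$, so we may assume that $d>400$ and that $\mu$ gives no mass to hyperplanes. Discard the dyadic cubes of side $R^{-1}$ and measure less than $R^{-d-1}$. The remaining points fall into boundedly many profile classes, so one class has measure $\gtrsim1$. Collinear triples are $\mu^3$-null, so this class contains sets $P_1,P_2,P_3$ as above.

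By Lemma \ref{thin} and Proposition \ref{good}, the $1$-good triples have measure $\gtrsim1$. By Cauchy--Schwarz and \eqref{energy}, their side lengths occupy $\gtrsim R^{3-2\gamma}$ boxes of side $R^{-1}$. This holds for all large $R$ in a geometric progression, and $\gamma$ is arbitrary.

\emph{Part (ii).} By Egorov's theorem, \eqref{homog} holds uniformly, for $r=\sqrt d\,2^{-k}$, on a set $E_0$ of positive measure. Fix three balls as above, each meeting $E_0$ in positive measure. Let $\nu$ be the distribution of the shape of $xyz$ under the product of the three restrictions of $\mu|_{E_0}$.

The points $x$ whose dyadic cube of side $R^{-u}$ has measure less than $R^{-\eta/2}\mu(B(x,\sqrt dR^{-u}))$ have total measure $\lesssim R^{-\eta/2}$. After removing them we have a common profile. Hence all triples outside a set of measure $\lesssim R^{-c}$ are as in Proposition \ref{good}. Move all points to the centres of their $1$-cubes, and let $\nu_R$ be the resulting distribution.

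Use the coordinates $(r_1,r_2,t)=(|x-z|,|y-z|,|\theta_x-\theta_y|^2)$. Let $\widehat\phi\in C_0^\infty(\R)$ equal $1$ near $0$, and put $\phi_l=R^l\phi(R^l\cdot)$. We claim that
\begin{equation}\label{band}
\|\nu_R*\Phi\|_1\lesssim R^{-c},\qquad\Phi=\phi_1\otimes\phi_1\otimes(\phi_{l'}-\phi_{l'-\eta}),\quad0.6<l'\le1 .
\end{equation}

To see this, weight each triple by the indicator that $(x,z)$ and $(y,z)$ are $1$-good. For each $i\le I(0,l')$ insert a further factor with values in $[0,1]$, depending on $z$, on $\theta_x$, and on the tangent at $\theta_x$ pointing to $\theta_y$. It equals $1$ when the plane $xyz$ is within $\la R^{-1}$ of a good plane with apex in $Q_1(z)$. It vanishes unless $\theta_x$ is within $\la R^{i-l'+3\eta}$, and the tangent within $\la R^{-i}$, of the directions of such a plane. It is smooth on the scales \eqref{moves}, with great circles in place of lines. Insert the same factors at $\theta_y$. The weighted measure $\nu'$ satisfies $\|\nu_R-\nu'\|\lesssim R^{-c}$.

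Expand $\|\nu'*\Phi\|_2^2$ and fix $Z$, with $l=1$. The kernels in $r_1,r_2$ are absorbed into $\lambda_{Z,1},\lambda_{Z,2}$. By \eqref{chart}, the kernel in $t$ is $R^{l'}\psi(R^{l'}w_Xw_Y\langle D,D\rangle)$. Fourier expansion in $\log(w_Xw_Y)$ removes the factor $w_Xw_Y$, at the cost of unimodular functions of $X$ and of $Y$. Null lines correspond to pairs of great circles, so the products of primed and unprimed weights have the smoothness of $i$-cutoffs. On the essential support of the integrand (M1) holds by construction, and (M2) holds because the two triples are $i$-good and congruent to within $R^{-i}$. We may therefore insert $i$-cutoffs equal to $1$ there. Lemma \ref{highlow}(b), \eqref{gain} and \eqref{energy} give
$$\|\nu'*\Phi\|_2^2\lesssim R^{2\gamma-0.15\epsilon}.$$
Taking $\gamma<\epsilon/20$ proves \eqref{band}.

Now let $|G|\le1$ and $|\nabla G|\le R^{0.9}$. By \eqref{band}, replacing $\nu$ by $\nu_R*(\phi_1\otimes\phi_1\otimes\phi_{0.6})$ changes $\int G\,d\nu$ by $O(R^{-c})$. Since $|x-y|^2=(r_1-r_2)^2+r_1r_2t$, the integral changes by $O(R^{-c})$ when $G$ is translated by at most $R^{-0.7}$ in the variable $|x-y|^2$. Permuting the three balls gives the same for the other two squared sides.

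In these three variables, let $\nu_k$ be the Littlewood--Paley piece of $\nu$ at frequency $2^k\approx R^{0.8}$. Then $\|\nu_k\|_1\lesssim|\int G\,d\nu|$ for some such $G$ with frequencies of size $2^k$. A smooth average of $G$ over translations of size $R^{-0.7}$ is negligible. Hence $\|\nu_k\|_1\lesssim2^{-ck}$, so $\nu$ is absolutely continuous. \qed

\section{Reducing the count to an operator estimate}\label{tooperator}

Let $Q,Q'\subset P_j$ and $S,S'\subset P_k$ be $a$-cubes, with $j\ne k$. Define
$$Ag(z,z')=R^{2f(a)+l-a}\iint_{\eqref{adj}}g(x,x')\,d\mu_l(x)\,d\mu_l(x').$$
Let $N(a,l)$ be the largest norm of $A:L^2(Q\times Q',\mu_l^2)\to L^2(S\times S',\mu_l^2)$. Our main operator estimate, proved in Sec.~\ref{operator}, is as follows.

\begin{theorem}\label{edge}
For all $a\le l$ we have $N(a,l)\lesssim R^{\sigma\Delta(a,l)+O(\zeta)}$.
\end{theorem}

Taking $g=1$, the number of quadruples of $l$-cubes in $Q\times Q'\times S\times S'$ satisfying \eqref{adj} is
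\begin{equation}\label{edges}
\lesssim R^{4(f(l)-f(a))-(l-a)+\sigma\Delta(a,l)+O(\zeta)} .
\end{equation}
Likewise, the $\mu_l^6$-measure of the $(x,x',x_1,x_1',z,z')$ in these cubes for which both $(x,x')$ and $(x_1,x_1')$ satisfy \eqref{adj} is
\begin{equation}\label{hinges}
\lesssim R^{-6f(a)-2(l-a)+2\sigma\Delta(a,l)+O(\zeta)} .
\end{equation}
The case $a=0$ is the first assertion of Proposition \ref{local}. We now drop the index $j$ from $\lambda_{Z,j}$.

\begin{lemma}\label{slab}
Let $p\le l'\le\min(l,2p+10\eta)$, and let $Q,Q',S,S'$ be $p$-cubes. Suppose that for some $Z\in S\times S'$ and some $X$ arising from $Q\times Q'$, the pair $(X,\vt)$ is $(i,p+i)$-marked, where $i\ge l'-p-10\eta$. Partition $\R^{2n}$ into slabs $\Sigma$ on which $\langle\cdot,\vt\rangle$ varies by $R^{-l'}$. If $\lambda_Z^{QQ'}$ is the part of $\lambda_Z$ arising from $Q\times Q'$, then
$$\int_{S\times S'}\sum_\Sigma\lambda_Z^{QQ'}(\Sigma)^2\,dZ\lesssim R^{3p-6f(p)-l'}K(p,l).$$
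\end{lemma}

\begin{proof}
The vector $\tilde\vt$ is a combination of $\tilde X$ and $(\omega,\omega')$, where $\omega\perp\theta_x$ and $\omega'\perp\theta_x'$ are unit vectors. Linearize on the cubes, using $|x-z|=|x'-z'|+O(R^{-p+\eta})$. Two points $(x,x')$, $(x_1,x_1')$ in the same slab then satisfy
$$|\omega\cdot(x-x_1)-\omega'\cdot(x'-x_1')|\le R^{-l'+O(\eta)}.$$
By Cauchy--Schwarz, the integral is at most $R^{3p-6f(p)-l'+O(\eta)}$ times the geometric mean of $H(Q,S,\omega;l',l)$ and $H(Q',S',\omega';l',l)$. By (M1), $Q$ is $p$-near a good plane with apex in $S$, and $\pm\omega$ is within $R^{p-l'+O(\eta)}$ of the direction in (P3). Such a change of $\omega$ alters $H$ by a factor $R^{O(\eta)}$. The same holds for $Q'$, so (P3) gives the bound.
\end{proof}

\begin{lemma}\label{thicken}
Let $\max(h+\eta,\frac{h+l'}2-2\eta)\le p\le l$. If $p\ge h+10\eta$, then
$$\cC(h,l',l)\lesssim K(p,l)\,\cC(h,\min(l',p),p).$$
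If $i\le I(h,l')$ and $h+i<p\le\min(l',h+2i+10\eta)$, then
$$\cC(h,l',l)\lesssim K(p,l)\,\cP(h+i,i,p,p).$$
\end{lemma}

\begin{proof}
Fix the six $p$-cubes of a configuration counted on the left. Moving its points to the centres moves $X,Y$ by $\lesssim R^{-p}$. The resulting configuration is counted on the right, with the same planes supplying its marks. So it suffices to compare contributions for fixed cubes.

Suppose $p\le l'$. For fixed $Z$, the differences $X-Y$ vary by $\lesssim R^{-p}$. Since $2p\ge h+l'-4\eta$, the quadratic constraint confines $\langle X-Y,\vt\rangle$ to an interval of length $R^{-l'+O(\eta)}$. Here $\vt$ is a marked direction for the index $\min(l'-p,I(h,l'))$, and the same $\vt$ serves for all $Z$ in the cubes. By Cauchy--Schwarz and Lemma \ref{slab}, the contribution on the left is
$$\lesssim K(p,l)R^{(n-1)h+3p-6f(p)} .$$
This is $K(p,l)$ times the weight of the centres on the right.

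If $p>l'$, discard the quadratic constraint and use \eqref{hinges} instead.
\end{proof}

\begin{lemma}\label{plank}
If $F\ge b$ on $[q,l]$, then $\cP(q,i,l',l)\lesssim R^{-(2-3\sigma)b+(2+3\sigma)F(i)+O(\zeta)}\,\cT(i)$.
\end{lemma}

\begin{proof}
By (M1) and (P1), a marked plank meets the images of at most $R^{2\sigma F(q)+O(\eta)}$ products of $q$-cubes. Cauchy--Schwarz and Lemma \ref{slab} give
$$\cP(q,i,l',l)\lesssim R^{2\sigma F(q)}K(q,l)\,R^{(d-2)(q-i)+3q-6f(q)}\,J,$$
where $J$ is the number of choices of four $q$-cubes and a direction $\vt$ that occur.

To bound $J$, first choose the configuration in (M2). There are $R^{6f(i)-3i}\cT(i)$ choices. It determines the $i$-cubes of $z,z'$, and it determines $\vt$ and the two planes to within $R^{-i+O(\eta)}$. By (P1), there are $R^{2\sigma F(i)+O(\eta)}$ choices for the $i$-cubes of $x,x'$. By \eqref{edges} and \eqref{lip}, there are then $\lesssim R^{4(f(q)-f(i))-(q-i)+\sigma F(i)+O(\zeta)}$ choices of $q$-cubes. Multiplying, we obtain $\cT(i)$ times $R$ to the power
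$$-(2-3\sigma)F(q)+(1+\sigma)\Delta(q,l)+(2+3\sigma)F(i)+O(\zeta).$$
Finally, $0\le\Delta(q,l)\le F(q)-b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
The plank term is bounded by Lemma \ref{plank}. For $\cC$, we deduce the estimate at level $b$ from the estimate at level $1.1b-O(\eta)$. The hypothesis is vacuous for $b>d$, so there are $O_{b_0}(1)$ steps.

Let $i$ be the largest scale with $i\le I(h,l')$ and $F(i)\le b/8$. By Lemma \ref{plank}, every plank count below, all of which have this $i$ and $q\ge h$, is
\begin{equation}\label{terminal}
\lesssim R^{-1.7b+O(\zeta)}\,\cT^*(l/2).
\end{equation}
By \eqref{short} we may assume $l'>h+2i+10\eta$. Call a scale \emph{low} if $F\le1.1b$ there. Let $p_2$ be the first low scale in $(h+i,l]$, if there is one.

Suppose first that $i':=p_2-h\le I(h,l')$. Then $F(i')>b/8$, and so
$$(1+\sigma)F(h+i')\le1.111b<1.113b\le(1-\sigma)(F(h)+F(i')).$$
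Take any pair counted by $\cC(h,l',l)$. By its mark of index $i'$, its two unprimed points are $p_2$-near one good plane. By \eqref{chart}, they subtend an angle comparable to $|X-Y|$. This contradicts (P2), so $\cC(h,l',l)=0$.

Otherwise Lemma \ref{thicken} applies at $p_2$, at the cost $K(p_2,l)\le R^{0.112b+O(\zeta)}$. If $p_2\le h+2i+10\eta$, we are done by \eqref{terminal}. If not, it remains to estimate $\cC(h,\min(l',p_2),p_2)$. When there is no low scale in $(h+i,l]$, we arrive at this point at no cost by putting $p_2=l$.

Let $p_1$ be the last low scale in $[h,h+i]$. Apply Lemma \ref{highlow}(a) repeatedly, with $i_1=i$ and pieces given by $p_1$-cubes, until \eqref{short} applies. If $p_1$ does not exist, use a single piece. By \eqref{T}, $T_j\le R^{0.022b+O(\eta)}$. We obtain plank counts obeying \eqref{terminal}, and counts $\cC(h',l'',p_2)$ with $h'>h$ and, if $p_1$ exists, $h'\ge p_1-\eta$. For the latter, $F\ge1.1b-O(\eta)$ on $[h',p_2]$, so the inductive hypothesis applies. The two resulting exponents are $0.134b-1.7b$ and $0.134b-1.54b$. Both are less than $-1.4b$.
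\end{proof}

\section{Estimating the operator}\label{operator}

We prove Theorem \ref{edge} in four steps. Only good pairs are used, and now $n=d$ and $X=(x,x')$.

\emph{Step 1: $N(a,l)\la N(a,p)N(p,l)$ for $a\le p\le l$.} Split the bilinear form of $A$ into blocks indexed by $p$-cubes. A nonzero block satisfies \eqref{adj} at scale $p$, and has norm at most $R^{2f(a)+p-a-2f(p)}N(p,l)$. Now replace $g$, on each product of $p$-cubes, by $R^{f(p)}$ times its $L^2$ norm there. This preserves the $L^2$ norm and produces the form at scale $p$.

\emph{Step 2: $N(a,l)\lesssim R^{\sigma\Delta(a,l)+O(\eta)}$ if $l\le2a+10\eta$.} Given $z,z',x'$, the point $x$ is confined to a slab of thickness $R^{-l+11\eta}$. If this slab contains a point belonging to a good pair in $Q\times S$, then (L3) bounds its measure. The same holds with $x$ and $z$ interchanged. Apply Schur's test.

\emph{Step 3: $N(a,l_0)\lesssim R^{O(\zeta^2)}$ if $a\ge\zeta$ and $F\ge F(a)$ on $[a,l_0]$.} Good pairs $(x_0,z_0)\in Q\times S$ and $(x_0',z_0')\in Q'\times S'$, with directions $\omega,\omega'$, give a point $(x_0,x_0')$ and a null vector $(\omega,\omega')/\sqrt2$. Mark everything obtained from these by the moves \eqref{moves}. Mark the other side in the same way, starting from $(z_0,z_0')$. All these null vectors lie within $\lesssim R^{-a}$ of a fixed $\vt_0$.

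Consider measures $g\mu_v^2$, where $v\ge l$ and $g\ge0$ is supported on products of $v$-cubes containing such a point $(x_0,x_0')$. Let $B(h,l)$ be the least constant with
$$\cC(h,l)[g\mu_v^2]\le B(h,l)\,R^{-(d-1)a}\|g\|_2^2 ,$$
where only pairs with direction within $\la R^{5\eta-a}$ of $\pm\vt_0$ are counted. The marks impose this restriction automatically on the counts produced by Lemma \ref{highlow} with $i_1=a$. We claim that, for $l\ge h+a$,
\begin{equation}\label{claim}
B(h,l)\lesssim R^{-F_*(h,l^-)-F_*(h+\zeta^3,l)+O(\zeta^2)},\qquad l^-=\max(l-a,h+a).
\end{equation}

First take a plank along $\vt_0$ through a point of the support. Let it have length $R^{-u}\le R^{a-q}$, width $R^{-q}$ and thickness $R^{-l}$, up to factors $R^{40\eta}$, where $a\le q\le l\le q+a+10\eta$. Along the plank the $q$-cube of $x$ determines that of $x'$, up to $R^{O(\eta)}$ choices. By (L1) and (L3), the plank has measure at most
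$$R^{F(q)-F_*(u,q)}R^{-2f(q)-(l-q)+\Delta(q,l)+O(\eta)}.$$
By Schur's test, the pairs whose difference lies in such a plank, weighted by $R^{l+(d-1)(q-a)}$, contribute at most
\begin{equation}\label{schur}
R^{-F_*(u,q)-F_*(q,l)+O(\eta)}R^{-(d-1)a}\|g\|_2^2 .
\end{equation}
With $u=h$ and $q=h+a$, this proves \eqref{claim} when $l\le h+2a+10\eta$.

For larger $l-h$ we use induction on $l-h$. Let the minimum $\beta$ of $F$ on $[h+\zeta^3,l-a]$ be attained at $p$.

Suppose $p\le\frac{h+l}2$. Apply Lemma \ref{highlow}(a) with $i_1=a$ and pieces given by $p$-cubes. The term $\cC(h,l-\eta)$ is covered by induction. By (L1), $T_j\le R^{\beta-F_*(h,l-a)+O(\eta)}$. In the other terms the two points lie in one piece. The inductive hypothesis with $h'\ge p-\eta$, and \eqref{schur} with $u\ge p$ and $q=l-a$, bound these terms with the constant $R^{-\beta-F_*(h+\zeta^3,l)+O(\eta)}$, apart from the loss already accumulated. Multiplying by $T_j$ gives the exponent in \eqref{claim}.

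Suppose $p>\frac{h+l}2$. Between two products of $p$-cubes the quadratic constraint is linear, up to an error $R^{-l+O(\eta)}$. The marks place the cubes among those described in (L2), with $(u,v)=(2p-l,p)$, and determine the direction to within $R^{p-l+O(\eta)}$. By \eqref{lip}, $F(p)-F_*(2p-l,p)=O(\zeta^3)$. Hence (L2) and Cauchy--Schwarz show that each slab in such a product has measure at most $R^{-2f(p)-(l-p)+\Delta(p,l)+O(\zeta^3)}$. Schur's test on each block, followed by the replacement in Step 1, gives
$$B(h,l)\lesssim R^{\beta-F_*(p,l)+O(\zeta^3)}B(h,p).$$
Since $F_*(h+\zeta^3,p)=\beta$, we again obtain the exponent in \eqref{claim}.

Lowering $l$ by $\eta$ costs $R^{o(1)}$. Each other step of the first kind raises $h$ by at least $\zeta^3-\eta$ and costs $R^{O(\eta)}$. Each step of the second kind lowers $l$ by at least $\zeta$ and costs $R^{O(\zeta^3)}$. The total loss is therefore $R^{O(\zeta^2)}$, and \eqref{claim} follows.

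Finally, $(Ag,g')\la R^{2f(a)-a}\,\cC(0,l_0)[g\mu_{l_0}^2,g'\mu_{l_0}^2]$. Apply Lemma \ref{highlow}(a), with $i_1=a$ and one piece on each side, until the second scale is $2a+10\eta$. The Schur test of Step 2 handles what remains. All other terms concern pairs in a single product of $a$-cubes. By \eqref{claim} and \eqref{schur}, their constants are $\lesssim R^{-2F(a)+O(\zeta^2)}$. Since $2f(a)-a-(d-1)a=2F(a)$, Step 3 is proved.

\emph{Step 4.} Trivially $N(a,l)\lesssim R^{O(\zeta)}$ for $l\le\zeta$, so by Step 1 we may assume $a\ge\zeta$. Let $a_1$ minimize $F$ on $[a,\min(a+\zeta,l)]$. Let $a_2\le l$ be maximal with $F\ge F(a_1)$ on $[a_1,a_2]$. Steps 1--3 give
$$N(a,a_2)\lesssim R^{\sigma(F(a)-F(a_1))+O(\zeta^2)} .$$
If $a_2<l$, then $a_2\ge a+\zeta$ and $F(a_2)\le F(a_1)+O(\eta)$, and we repeat from $a_2$. There are at most $1/\zeta$ rounds, and the exponents telescope to at most $\sigma\Delta(a,l)+O(\zeta)$. \qed

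\section{Estimating the high frequencies}\label{fourier}

We prove Lemma \ref{highlow}. For (a), majorize the count by a kernel of the shape in (b), with nonnegative cutoffs and with $\psi$ replaced by some $\psi_0\ge0$ whose Fourier support is in $|\tau|\la1$. The frequencies $|\tau|\lesssim R^{-\eta}$ of $\psi_0$ contribute a function $\la R^{-\eta}(1+R^{-\eta}|t|)^{-M}$, which gives $\cC(h,l-\eta)$. The rest is covered by (b).

For (b), choose an $R^{-i}$-net $\Theta_i$ of null directions for each $i\le i_0$. Give each element of $\Theta_i$ a parent in $\Theta_{i-\eta}$ within $R^{\eta-i}$. Localize the direction of $D$ to caps about the $\vt\in\Theta_{i_0}$. On the cap about the ancestor $\vt(i)\in\Theta_i$, expand $\chi_i$ in a Fourier series in $\log|D|$ and the direction of $D$. Only $R^{o(1)}$ terms matter. Each coefficient $\chi_{\vt(i)}(X)$ is supported where $(X,\vt(i))$ is marked, and is smooth on the scales \eqref{moves}. Doing the same for $\chi_i'$, we reduce to
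$$\sum_{\vt\in\Theta_{i_0}}\iint\mathcal K_\vt(X-Y)\,dg_\vt(X)\,dg'_\vt(Y),\qquad g_\vt=\prod_{i\le i_0}\chi_{\vt(i)}\cdot\lambda ,$$
where $|\lambda|\le\lambda_1$ and $g'_\vt$ is defined similarly.

The volume of the essential support of $\mathcal K_\vt$ gives $|\widehat{\mathcal K}_\vt|\le R^{2i_0-nl+O(\eta)}$. Let $\vt^*$ be the vector representing $\langle\cdot,\vt\rangle$. Write $\psi$ as a Fourier integral. By non-stationary phase, $\widehat{\mathcal K}_\vt(\xi)$ is negligible unless $R^{l-2\eta}\la|\xi|\la R^l$ and $\xi$ makes an angle $\la R^{-i_0}$ with $\pm\vt^*$. On the essential support, each derivative of $\mathcal K_\vt$ along $\vt$ costs $\la R^{l-2i_0+\eta}$. Fix a dyadic value $\Lambda$ of $|\xi|$ and, for $\vt\in\Theta_i$, put
$$U_\vt=\{\xi:|\xi|\approx\Lambda,\ \angle(\xi,\pm\vt^*)\la R^{-i},\ |\xi\cdot\vt|\la R^{l-2i+\eta}\}.$$
By Plancherel and Cauchy--Schwarz, it suffices to prove $W_{i_0}(\lambda)\lesssim R^{O(\eta)}\cM_1$, where
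$$W_i(\lambda)=R^{2i-nl}\sum_{\vt\in\Theta_i}\int_{U_\vt}|\widehat{g_\vt}|^2,\qquad g_\vt=\prod_{i'\le i}\chi_{\vt(i')}\cdot\lambda .$$

The integral is at most $\|g_\vt*\varphi_\vt\|_2^2$, where $\widehat{\varphi_\vt}$ is a bump adapted to $U_\vt$. The function $\varphi_\vt$ is concentrated on the dual plank, which lies in the tube \eqref{moves}. Pointwise Cauchy--Schwarz therefore separates the pieces of $\lambda$, at the cost $T_1$. From now on $\lambda$ is dominated by one piece. We shall use
\begin{equation}\label{height}
R^{2i-nl}\|\varphi_\vt\|_2^2\le R^{l+(n-1)(l-2i)+O(\eta)} .
\end{equation}

Let $i>\max(i_1,5\eta)$, and let $\mathcal B$ run over the dyadic cubes of side $R^{2i-l-3\eta}$. We claim that
\begin{equation}\label{step}
W_i(\lambda)\la\sum_{\mathcal B}W_{i-\eta}(\lambda|_{\mathcal B})+R^{O(\eta)}\sum_{k=1,2}\cC(l-2i+k\eta,l-6\eta)[|\lambda|].
\end{equation}

First, the frequencies of $\chi_{\vt(i)}$ are $\la R^{l-2i-3\eta}$ along $\vt$ and $\la R^{l-i-3\eta}$ in all directions, and its Fourier transform has $L^1$ norm $\la1$ after localization to a tube \eqref{moves}. Since $\varphi_\vt$ is concentrated in one such tube, Plancherel and the bound $|\chi_{\vt(i)}|\la1$ let us delete this factor after enlarging $U_\vt$ within its tolerance. The resulting measure $g$ depends only on the parent of $\vt$.

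Next, expand $\|g*\varphi_\vt\|_2^2$ over the cubes $\mathcal B$. Equal or adjacent cubes contribute $\lesssim\sum_{\mathcal B}\|g|_{\mathcal B}*\varphi_\vt\|_2^2$. For the other pairs, $D=X-Y$ satisfies
$$R^{2i-l-3\eta}\le|D|\la R^{2i-l-\eta},\quad\operatorname{dist}(D,\R\vt)\la R^{i-l+2\eta},\quad|\langle D,\vt\rangle|\la R^{2\eta-l}.$$
So the direction of $D$ is within $\la R^{5\eta-i}$ of $\pm\vt$, which leaves $R^{O(\eta)}$ choices of $\vt$. Also $|\langle D,D\rangle|\la R^{2i-2l+4\eta}$. The remaining factors of $g$ supply marks of every index up to $I(l-2i+k\eta,l-6\eta)=i-6\eta$. By \eqref{height}, these pairs give the second term of \eqref{step}.

Finally, $|\widehat{g|_{\mathcal B}}|^2$ is dominated by its averages over balls of radius $R^{l-2i+3\eta}$, up to rapidly decaying tails. The set $U_\vt$ fills a fraction $\la R^{-2\eta}$ of such a ball. The radius is $\la\Lambda R^{-i}$, so the thickened sets $U_\vt$ have overlap $R^{o(1)}$. They lie in the set belonging to the parent $\vt_1$, because $|\langle\vt,\vt_1\rangle|\le|\vt-\vt_1|^2$. The factor $R^{-2\eta}$ is exactly the change of normalization from $W_i$ to $W_{i-\eta}$. This proves \eqref{step}.

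Iterate until $i=\min(i_0,\max(i_1,5\eta))$. Taking absolute values and using \eqref{height}, the last term is at most $R^{O(\eta)}\cP(l-i_1,i_1,l)[|\lambda|]$. \qed

\section{Typical lines and planes}\label{typical}

\subsection{Proof of Lemma \ref{thin}}
We use Ren's theorem in two forms. Let $k-1<\alpha\le k<D$ with $k$ an integer. Let $\nu_1,\nu_2$ be probability measures with separated supports in the unit ball of $\R^D$, satisfying $\nu_j(B(x,r))\lesssim r^\alpha$.
\begin{itemize}
\item[(R1)] \cite[Sec.~8]{Ren} Suppose both measures vanish on $k$-planes. Then for $\nu_1$-almost every $x$, every set of positive $\nu_2$-measure has radial projection from $x$ of Hausdorff dimension at least $\alpha$.
\item[(R2)] \cite[Theorem 1.13]{Ren}; see also \cite[Sec.~4]{DORZ}. Given $\eta,\eta'>0$, there is $c>0$ with the following property. Let $\delta<t<1$, and suppose the $t$-neighbourhood of every $k$-plane has $(\nu_1+\nu_2)$-measure less than $\delta^{\eta'}$. After deleting a set of pairs of $\nu_1\times\nu_2$-measure $\lesssim\delta^c$, the points paired with any $x$ have $\nu_2$-measure $\lesssim\delta^{\alpha-\eta}/t$ in each $\delta$-tube through $x$. The constants depend only on the exponents, the Frostman constants and the separation.
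\end{itemize}

Projection from the span of $j$ points sends $y$ to the direction of its component perpendicular to that span. In projective charts it is a composition of $j$ radial projections. For $j\le200$ these take place in dimensions $D\ge d-199>\lfloor d/2\rfloor+1$. A \emph{wedge} is the preimage of a ball under such a projection. Every point lies at distance $\gtrsim v_0$ from the span of some facet of a simplex of volume $v_0$ in the unit cube. So the $\delta$-neighbourhood of the span of the simplex is covered by wedges of aperture $\lesssim\delta/v_0$, about the facets, centred on that span. It is therefore enough to bound wedges.

Suppose $\mu$ vanishes on hyperplanes. Then so do its projections. Fix $s'\le s$ slightly greater than $\frac d2$. A measure vanishing on sets of dimension less than $s'$ is a countable sum of $\alpha$-Frostman measures, for any $\alpha<s'$. By (R1) and induction, the projection of $\mu$ from almost every $j$-tuple vanishes on such sets. Its lower local dimension is then at least $s'$ almost everywhere. So the wedges of aperture $\delta$ belonging to almost every tuple have measure $O(\delta^{d/2})$, and $\rho\to0$.

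Now assume \eqref{decay}. Simplices of volume less than $\delta^\eta$ then have measure $O(\delta^c)$. We prove the following by induction on $j$: for every $\eta>0$, outside a set of tuples $(y_0,\dots,y_j)$ of measure $O(\delta^c)$, the $\delta$-neighbourhood of the span has measure at most $\delta^{d/2-\eta}$. The case $j=0$ is \eqref{frost}.

Let $\eta_1$ be much smaller than $\kappa\eta$ and than the constant $c$ in (R2) for $\eta'=\kappa\eta/2$. Given $y_0,\dots,y_{j-2}$, discard the $y$ within $\delta^{\eta_1}$ of their span. Discard also those $y$ for which the inductive statement, with $\eta_1$, fails for $(y_0,\dots,y_{j-2},y)$ at some dyadic scale in $[\delta,\delta^{\eta_1}]$. Project the rest of $\mu$ from the span and smooth at scale $\delta$; for $j=1$ there is no projection. The resulting measure gives mass at most $\delta^{-O(\eta_1)}r^{d/2}$ to balls of radius $r$, and it satisfies \eqref{decay}.

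Pairs closer than $\delta^{C\eta_1}$ are negligible if $C$ is large. Cover the other pairs by $\delta^{-O(\eta_1)}$ Whitney pairs of cubes. Rescale each pair, multiply the measures by $\delta^{O(\eta_1)}$, and add multiples of Lebesgue measure to obtain probability measures with bounded Frostman constants. Then (R2) applies with $\alpha=\frac d2$ and $t=\delta^\eta$. After deleting a set of tuples of measure $O(\delta^{c'})$, every wedge of aperture $\delta$ has measure at most $\delta^{d/2-3\eta}$. A wedge whose full measure exceeds twice this bound consists mostly of deleted points. So the tuples whose last point lies in such a wedge also have measure $O(\delta^{c'})$. As $\eta$ is arbitrary, the induction closes. Summing over dyadic $\delta\in[R^{-1},R^{-\eta/d}]$ proves the lemma. \qed

\subsection{Proof of Proposition \ref{good}}
There are boundedly many choices of scales, so we treat each separately. The constant $100$ in the definition of ``near'' may be replaced by any larger constant in these arguments, and we do so where needed. Discard the triples that are not thin.

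Fix $x$ and $\xi\ne0$, and let $W$ be the span of $y_1-x,\dots,y_r-x$. For $t\ge R^{-1}$,
\begin{equation}\label{incidence}
\mu^r\{(x,y_1,\dots,y_r)\text{ is thin and }\operatorname{dist}(\xi,W)\le t|\xi|\}\le R^{O(\eta)}t^{d/2}.
\end{equation}
Indeed, for small $t$ some $y_k-x$ has a coefficient $\gtrsim|\xi|$ in the approximation of $\xi$. If the other points are fixed, all such $y_k$ lie within $R^{O(\eta)}t$ of one thin span.

For a $u$-cube $Q$, define $e(Q,W,v)$ like $e(Q,\omega,v)$, using the projection to $W$ and the factor $R^{2f(u)+r(v-u)}$. Rescale $R^{f(u)}\mu_v|_Q$ to a measure $m$ on the unit cube. Then $e(Q,W,v)$ is $\la$ the integral of $|\widehat m|^2$ over $|\xi|\la R^{v-u}$, $\operatorname{dist}(\xi,W)\la1$. By Plancherel, the integral over all $|\xi|\le R^i$ is at most $R^{di+f(u)-f(u+i)+O(\eta)}$. So \eqref{incidence} gives
\begin{equation}\label{average}
\int_{\rm thin}e(Q,W,v)\,d\mu^r\le R^{\Delta(u,v)+O(\eta)} .
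\end{equation}

\emph{(L1).} At most $R^{f(v)-f(h)+O(\eta)}$ $v$-cubes lie at distance about $R^{-h}$ from $x$. By \eqref{incidence}, each is $v$-near the line $xz$ with probability at most $R^{-\frac d2(v-h)+O(\eta)}$. Sum over $u\le h\le v$ and apply Markov's inequality.

\emph{(L2).} Fix a $v$-cube $Q$. Consider the $z$ for which the line from $z$ to $Q$ is $v$-near a thin line. Since $l-v\le v$, the proof of \eqref{average} applies to them. Thus $e(Q,\omega,l)>LR^{\Delta(v,l)}$ for a set of such $z$ of measure at most $R^{O(\eta)}/L$. Let $T$ be the bound in (L1). Given $Q$ and $z$, the $x$ that satisfy (L1) and have $Q$ among their cubes have measure at most $TR^{-f(v)+O(\eta)}$. Sum over the at most $3R^{f(v)+\eta}$ cubes $Q$, and take $L=TR^{C\eta}$.

\emph{(L3).} Call $(x,z)$ bad if its slab has measure greater than $LR^{-f(u)-(v-u)}$. Suppose the bad pairs have measure at least $R^{-\eta}+2\rho^\sigma$. By H\"older's inequality, the thin tuples $(x,z_1,\dots,z_{100})$ with every $(x,z_k)$ bad have measure at least $R^{-O(\eta)}$.

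Fix $Q=Q_u(x)$ and the $z_k$, and let these $x$ form a fraction $\pi$ of $R^{-f(u)}$. For each $k$ they lie in $R^{v-u+O(\eta)}/L$ slabs of thickness $R^{-v}$. So their projection to $W$ meets at most $R^{100(v-u)+O(\eta)}L^{-100}$ cubes of side $R^{-v}$. By Cauchy--Schwarz,
$$e(Q,W,v)\ge\pi^2L^{100}R^{-O(\eta)}.$$
Integrate over the tuples, use H\"older's inequality again, and compare with \eqref{average}. This gives $L^{100}\le R^{\Delta(u,v)+O(\eta)}$.

\emph{(P1).} By symmetry it suffices to count cubes in $P_1$. Suppose that, for triples of measure at least $R^{-\eta}+2\rho^\sigma$, more than $T$ such cubes are $v$-near the plane. By H\"older's inequality, there are points $y_1,z_1,\dots,y_{100},z_{100}$ and a set $Y\subset P_1$ with $\mu(Y)\ge R^{-O(\eta)}$ and the following property. For $x\in Y$ the whole tuple is thin, and each plane $xy_kz_k$ has more than $T$ such cubes near it.

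For each $k$, partition the $v$-cubes of $P_1$ into classes by wedges of aperture $R^{-v}$ about the line $y_kz_k$. At least $R^{f(v)-O(\eta)}$ cubes meet $Y$, and they occupy at most $R^{f(v)+O(\eta)}/T$ classes. Repeatedly delete any class containing fewer than $TR^{-C\eta}$ of the remaining cubes. If $C$ is large, some cubes survive.

Start at a surviving cube and take $100$ steps, the $k$th within a class of the $k$th partition. There are at least $T^{100}R^{-O(\eta)}$ such paths. In homogeneous coordinates, the $k$th step adds a bounded combination of $y_k$ and $z_k$, with error $O(R^{-v})$. Since the simplex has volume at least $R^{-\eta}$, the endpoint determines the path up to $R^{O(\eta)}$ choices. All endpoints lie within $O(R^{-v})$ of one thin span, so there are at most $R^{F(v)+O(\eta)}$ of them. Hence $T^{100}\le R^{F(v)+O(\eta)}$.

From now on we consider only triples satisfying (P1).

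\emph{(P2).} Put $p=h+i$ and fix $z$. We estimate the expected number of offending pairs of $p$-cubes $(Q,Q_1)$, omitting factors $R^{O(\eta)}$. There are $R^{f(p)}$ choices of $Q$. The cube $Q_1$ lies within $R^{-h}$ of the line from $z$ to $Q$, so (P1) leaves $R^{\sigma F(h)+f(p)-f(h)}$ choices. The two cubes determine the plane to within $R^{-i}$, which confines $y$ to measure $R^{\sigma F(i)-f(i)}$. Then $z,y,Q$ determine the plane to within $R^{-p}$, which confines $x$ to measure $R^{\sigma F(p)-f(p)}$. The product is
$$R^{(1+\sigma)F(p)-(1-\sigma)(F(h)+F(i))+O(\eta)}\le R^{-\eta}.$$

\emph{(P3).} Fix $z$ and $Q$. Let $S=Q_p(z)$, and let $\omega_0$ be the direction from $z$ to the centre of $Q$. We average over those $y$ for which the plane through $z,y,Q$ is $p$-near a thin plane. For $t\ge R^{-p}$, the direction $\omega\in\omega_0^\perp$ falls in a given $t$-cap with probability at most $R^{O(\eta)}t^{d/2}$.

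Express $H$ by Plancherel, and consider the part where the third frequency is about $R^v$, with $p\le v\le l'$. The case $v=p$ includes all lower frequencies. Since $|x-x_1|\lesssim R^{-p}$, the Fourier transform in this variable is locally constant on the scale $R^p$. As in \eqref{average}, we replace the integral over $\R\omega$ by one over $\omega_0^\perp$ and apply Plancherel again. The average of this part is at most
$$R^{6f(p)+2(l-p)+(\frac d2-1)(v-p)+O(\eta)}\,\mu_l^6(G).$$
Here $G$ consists of the tuples counted in \eqref{hinges}, for the cubes $Q,Q,S,S$, in which $x-x_1-x'+x_1'$ has $\omega_0^\perp$-component at most $R^{-v+O(\eta)}$.

The two distance conditions bound the $\omega_0$-component in the same way, because $v\le2p+O(\eta)$. So each pair of $v$-cubes for $(x,x')$ is compatible with at most $R^{f(v)-f(p)+O(\eta)}$ pairs for $(x_1,x_1')$. By Cauchy--Schwarz we may take the two pairs equal, at the cost of this factor. Now use \eqref{edges} at scales $(p,v)$ and \eqref{hinges} at scales $(v,l)$. The average is at most $R$ to the power
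$$F(p)-F(v)+\sigma\Delta(p,v)+2\sigma\Delta(v,l)+O(\zeta)\le(1+\sigma)\Delta(p,l)+O(\zeta).$$
By Markov's inequality, $H>K(p,l)$ for a set of $y$ of measure at most $R^{-\sigma F(p)-\zeta}$. Given $z,y,Q$, (P1) confines $x$ to measure $R^{\sigma F(p)-f(p)+O(\eta)}$. Summing over $Q$ completes the proof. There is no circularity, since Theorem \ref{edge} uses only (L1)--(L3). \qed

\section{Sharpness, and an application to finite sets}\label{sharp}

Let $0<s<\frac d2$, and let $k_j$ be a rapidly increasing sequence of integers. Following \cite{F}, build a Cantor set $A\subset[0,1]$ whose $j$th generation consists of intervals of length $k_j^{-d/s}$ centred on $k_j^{-1}\mathbb Z$. Give all intervals of one generation the same number of children, as large as possible. The natural measure on $A$ is $t$-Frostman for every $t<s/d$. Its $d$-fold product on $E=A^d$ is $dt$-Frostman, and satisfies \eqref{decay} and \eqref{homog}.

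The grid of mesh $k_j^{-1}$ determines $O(k_j^2)$ distances. So $T_2(E)$ is covered by $O(k_j^6)$ boxes of side $O(k_j^{-d/s})$. It has measure zero and lower Minkowski dimension at most $6s/d<3$. Thus $\frac d2$ cannot be lowered in either part of Theorem \ref{main}.

Under \eqref{decay}, the constants in the proof of part (i) depend only on those in \eqref{frost} and \eqref{decay}. Applying that proof to the $\delta$-neighbourhood of a finite set gives the following.

\begin{corollary}
Let $d>400$, $s>\frac d2$ and $\kappa,\gamma,C>0$. Let $P\subset[0,1]^d$ be finite. Suppose that for $r\ge\delta$ every ball of radius $r$ contains at most $Cr^s|P|$ points of $P$, and the $r$-neighbourhood of every hyperplane contains at most $Cr^\kappa|P|$. Then $T_2(P)$ contains at least $c\,\delta^{-3+\gamma}$ points that are $\delta$-separated, where $c=c(d,s,\kappa,\gamma,C)>0$.
\end{corollary}

When $|P|=\delta^{-s}$ and $s$ decreases to $\frac d2$, the exponent of $|P|$ tends to $\frac6d$. The integer grid shows that no larger exponent is possible.

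\end{document}
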